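\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Pb}{\mathbb P_b(N+1)}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\func}{\mathfrak F}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{d}
\DeclareMathOperator{\Div}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

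\title[Minimizing movements for partitions]{Optimal time regularity and consistency of minimizing movements for mean curvature flow of partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that generalized minimizing movements for the forced anisotropic mean curvature flow of a bounded partition of $\R^n$ exist and are $\frac12$-H\"older continuous in time, for arbitrary anisotropies and mobilities and for forces in $L^n_{\rm loc}$ satisfying a one-sided linear bound at infinity. The exponents $\frac12$ and $n$ are optimal. In the isotropic unforced case we prove the sharp energy-dissipation inequality without assuming convergence of the perimeters. We also show in this case that the scheme converges to the classical flow of a regular planar network, or of a double bubble in $\R^3$.
\end{abstract}

\maketitle

\section{Introduction}

The grains of a polycrystal form a partition of space whose interfaces move so as to reduce their surface energy. In the simplest model, the normal velocity of each interface equals its mean curvature, and the surface tensions balance at the junctions. More realistic models include anisotropies, mobilities and bulk forces. Since the evolution develops singularities, it can be continued for all times only in a weak sense.

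Weak multiphase flows have been obtained from Brakke's construction \cite{KT} and, assuming convergence of the energies, by thresholding \cite{LO}. This paper concerns De Giorgi's extension to partitions \cite{DG} of the scheme of Almgren--Taylor--Wang \cite{ATW} and Luckhaus--Sturzenhecker \cite{LS}. We use the setting of Bellettini, Chambolle and Kholmatov \cite{BCK}. Let $\Pb$ be the set of partitions of $\R^n$ into $N+1$ phases, the first $N$ of which are bounded. Given norms $\phi_j$ (anisotropies), norms $\psi_j$ (mobilities) and functions $H_j$ (forces), set
$$
\func(\cA,\cE,\lambda):=\sum_{j=1}^{N+1}\Big(P_{\phi_j}(A_j)+\lambda\int_{A_j\Delta E_j}\dist_{\psi_j}(x,\p E_j)\,dx+\int_{A_j}H_j\,dx\Big).
$$

\begin{definition}[\textbf{Generalized minimizing movement}]
A discrete flow starting from $\cG\in\Pb$ is a family $\cL(\lambda,k)$, defined for large $\lambda$ and integers $k\ge0$, such that $\cL(\lambda,0)=\cG$ and $\cL(\lambda,k+1)$ minimizes $\func(\cdot,\cL(\lambda,k),\lambda)$ in $\Pb$. We write $\cM\in GMM(\func,\cG)$ if, for some discrete flow and along some diverging sequence of $\lambda$'s, $\cL(\lambda,[\lambda t])\to\cM(t)\in\Pb$ in $L^1(\R^n)$ for every $t\ge0$.
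\end{definition}

Bellettini and Kholmatov \cite{BK} proved that Euclidean GMM exist and are $\frac1{n+1}$-H\"older continuous in time. The main theorem of \cite{BCK} extends this to anisotropies satisfying a closeness condition, and to forces in $L^p_{\rm loc}$, $p>n$, with $H_j\ge H_{N+1}$ outside a ball. The exponent $\frac12$ is reached in \cite{BCK} in two cases: for two phases, and for equal anisotropies, equal mobilities and no forcing. Our first result removes these restrictions (see Theorem \ref{teo:existence} and Section \ref{sec:optimal} for the precise statements). We assume only that
\begin{equation}\label{H}
\begin{cases}
H_1,\dots,H_{N+1}\in L^n_{\rm loc}(\R^n),\qquad H_{N+1}\in L^1(\R^n),\\
H_j-H_{N+1}\ge-\gamma|x|\ \text{ a.e. in }\R^n\setminus B_R(0),\quad j\le N,\quad\text{for some }R,\gamma\ge0.
\end{cases}
\end{equation}

\begin{theorem}\label{teo:intro1}
Let the anisotropies and the mobilities be arbitrary, and assume \eqref{H}. Then $GMM(\func,\cG)\neq\emptyset$ for every $\cG\in\Pb$, and every GMM is $\frac12$-H\"older continuous on $(0,T]$ for all $T>0$. This holds on $[0,T]$ if the boundaries of the initial phases are Lebesgue negligible. On the other hand, for a compactly supported force belonging to $L^p$ for all $p<n$, a GMM may jump at a positive time.
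\end{theorem}

The two-phase proof rests on the fact that one step moves the boundary by at most $C\lambda^{-1/2}$. As observed in \cite{BCK}, this may fail for a phase of a partition, which could nucleate at a distant junction. We therefore give up density estimates for the single phases. We show that a phase occupying a fixed fraction of a ball of radius $\lambda^{-1/2}$ was close to that ball at the previous step. The filling-in argument of \cite{LS}, applied to such a phase only, gives density estimates for the \emph{union} of the interfaces up to the scale $\lambda^{-1/2}$, and these suffice.

Our second result concerns the problem, left open in \cite{BCK}, of whether GMM agree with the classical flow. This is known for two phases \cite{ATW} and for bounded phases at positive distance from each other \cite{BK}. In the presence of junctions it was open even for Euclidean planar networks. The precise statements are Theorems \ref{teo:EDI} and \ref{teo:consistency} and Corollary \ref{cor:networks}.

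\begin{theorem}\label{teo:intro2}
Let $\phi_j=\psi_j=a_j|\cdot|$ with $a_j>0$, and let $H_j=0$.
\begin{itemize}
\item[(a)] In any dimension, every GMM satisfies De Giorgi's sharp energy-dissipation inequality in the varifold sense.
\item[(b)] If $\cC(t)$, $t\in[0,T]$, is a calibrated flow, then every discrete flow starting from $\cC(0)$ converges to $\cC$ on $[0,T]$. In the Euclidean case this applies to smooth curvature flows of regular planar networks and of regular double bubbles in $\R^3$.
\end{itemize}
\end{theorem}

Calibrated flows, and the relative entropy computation used in (b), are due to Fischer, Hensel, Laux and Simon \cite{FHLS}. We take the existence of calibrations from \cite{FHLS,HL1}. The formulation in (a) is modelled on Hensel--Laux \cite{HL2}.

The closest result on the scheme itself is by De Gennaro and Stuvard \cite{DS}, who prove that for two phases and $n\le7$ its varifold limits are Brakke flows. As they do, we test the minimality of an iterate with a smooth deformation of the preceding one. Their curvature bounds and their calibration of the discrete minimizers are specific to two phases. We use instead a uniform partial regularity result, valid in all dimensions. We do not prove Brakke's inequality for partitions, and consistency with general anisotropies, mobilities or forces remains open.

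Section \ref{sec:notation} contains the preliminaries and Section \ref{sec:density} the density estimates. Theorem \ref{teo:intro1} is proved in Section \ref{sec:existence}, and the two parts of Theorem \ref{teo:intro2} in Sections \ref{sec:dissipation} and \ref{sec:consistency}.

\section{Notation and preliminaries}\label{sec:notation}

Throughout, $n\ge2$ and $N\ge1$. We write $B_r(x)$ for the open ball, $\omega_n:=|B_1(0)|$, and $\dist_\psi(x,S):=\inf_{y\in S}\psi(x-y)$, with $\inf\emptyset=+\infty$. Euclidean norms are omitted from the notation, and $\cN_r(S):=\{\dist(\cdot,S)<r\}$.

For sets of finite perimeter we refer to \cite{AFP,Maggi}. Such a set $E$ is identified with its points of density one, so that $\p E$ is the support of $D\chi_E$. Its reduced boundary is $\p^*E$, its outer normal is $\nu_E$, and $P_\phi(E,S):=\int_{S\cap\p^*E}\phi(\nu_E)\,d\cH^{n-1}$. We recall the comparison with convex sets (see \cite[Section 4]{BCK}):
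\begin{equation}\label{convex}
P_\phi(E\cap D)\le P_\phi(E)\qquad\text{if $E$ is bounded and $D$ is closed and convex.}
\end{equation}

We use the regularity theory of De Giorgi and Tamanini in the following form; see \cite[Theorems 21.14, 26.3 and 26.6]{Maggi}.

\begin{theorem}\label{teo:DGT}
Let $B$ be a ball and $\Lambda\ge0$. Let the sets $F_k$ satisfy $P(F_k,B)\le P(F',B)+\Lambda|F'\Delta F_k|$ whenever $F'\Delta F_k\subset\subset B$. Suppose that $F_k\to F$ in $L^1(B)$ and $x\in B\cap\p^*F$. Then for every $\eps>0$ there is $r>0$ such that, for all large $k$, $F_k$ coincides in $B_r(x)$ with the subgraph of an $\eps$-Lipschitz function on $\nu_F(x)^\perp$.
\end{theorem}

The following standard argument will be needed twice.

\begin{lemma}\label{lem:ode}
For every $L>0$ there is $\eta=\eta(n,L)\in(0,\omega_n/2]$ with the following property. Let $V$ have locally finite perimeter, let $m(s):=|V\cap B_s(x)|$, and suppose that
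$$
P(V,B_s(x))\le Lm'(s)+\frac Lr\,m(s)+\frac{n\omega_n^{1/n}}4\,m(s)^{\frac{n-1}n}\qquad\text{for a.e. }s\in(0,r).
$$
If $m(r)\le\eta r^n$, then $m(r/2)=0$.
\end{lemma}

\begin{proof}
By the isoperimetric inequality, $n\omega_n^{1/n}m^{\frac{n-1}n}\le P(V,B_s(x))+m'$ for a.e. $s$. Moreover $m/r\le\eta^{1/n}m^{\frac{n-1}n}$. So for small $\eta$ we have $2(L+1)m'\ge n\omega_n^{1/n}m^{\frac{n-1}n}$. If $m(r/2)>0$, integration over $(r/2,r)$ gives $m(r)\ge\omega_n(4L+4)^{-n}r^n$, which is false for small $\eta$.
\end{proof}

\subsection{Bounded partitions}
A partition $\cA=(A_1,\dots,A_{N+1})$ consists of disjoint, possibly empty, sets of locally finite perimeter which cover almost all of $\R^n$. It belongs to $\Pb$ if $A_1,\dots,A_N$ are bounded. We set
$$
\p\cA:=\bigcup_j\p A_j,\qquad \Per_\Phi(\cA,S):=\sum_jP_{\phi_j}(A_j,S),\qquad|\cA\Delta\cE|:=\sum_j|A_j\Delta E_j|.
$$
The Euclidean version $\Per(\cA,\cdot)$ is regarded as an outer measure. Note that $x\notin\p\cA$ if and only if a single phase fills a ball around $x$.

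For $i\ne j$ let $\Sigma_{ij}(\cA):=\p^*A_i\cap\p^*A_j$, oriented by $\nu_{ij}:=\nu_{A_i}$. By \cite[Theorem 4.17]{AFP},
\begin{equation}\label{structure}
\text{$\cH^{n-1}$-a.e. point of $\R^n$ belongs to some $A_j$ or to some $\Sigma_{ij}(\cA)$.}
\end{equation}
We fix positive constants such that $c_\Phi\le\phi_j\le C_\Phi$ and $c_\Psi\le\psi_j\le C_\Psi$ on $\mathbb S^{n-1}$ for all $j$.

\subsection{The dissipation}
Given $\cE\in\Pb$, let $\delta_i:=\dist(\cdot,E_i)$. The cost of assigning a point to the phase $i$ is
$$
\rho_i:=0\ \text{ on }E_i,\qquad\rho_i:=\dist_{\psi_i}(\cdot,\p E_i)+\dist_{\psi_j}(\cdot,\p E_j)\ \text{ on }E_j,\quad j\ne i.
$$
With this notation,
$$
\sigma(\cA,\cE):=\sum_j\int_{A_j\Delta E_j}\dist_{\psi_j}(x,\p E_j)\,dx=\sum_i\int_{A_i}\rho_i\,dx.
$$
On $E_j$, $j\neq i$, we have $\dist(\cdot,\p\cE)\le\dist(\cdot,\p E_j)\le\dist(\cdot,\p E_i)=\delta_i$. Hence
\begin{equation}\label{rho}
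c_\Psi\delta_i\le\rho_i\le2C_\Psi\delta_i\qquad\text{a.e. in }\R^n.
\end{equation}
In particular $\rho_i\ge c_\Psi r$ a.e. outside $E_i\cup\cN_r(\p\cE)$. Since $|\cA\Delta\cE|=2\sum_i|A_i\setminus E_i|$, we get
\begin{equation}\label{cheb}
|\cA\Delta\cE|\le2|\cN_r(\p\cE)|+\frac2{c_\Psi r}\,\sigma(\cA,\cE)\qquad\text{for all }r>0.
\end{equation}

\section{Density estimates for minimizers}\label{sec:density}

In this section and the next one, $c$, $C$ and $\eta$ are positive constants depending only on $n,c_\Phi,C_\Phi,c_\Psi,C_\Psi$. We call a ball $B_r(x)$ \emph{admissible} if
$$
\lambda r^2\le1\qquad\text{and}\qquad\big\|\max_{i,j}|H_i-H_j|\big\|_{L^n(B_r(x))}\le\frac{c_\Phi n\omega_n^{1/n}}4.
$$

\begin{theorem}[\textbf{Density estimates}]\label{teo:density}
Let $\cE\in\Pb$, let $\cA$ minimize $\func(\cdot,\cE,\lambda)$, and let $B_r=B_r(x)$ be admissible. Then:
\begin{itemize}
\item[(a)] $\Per(\cA,B_r)\le Cr^{n-1}$;
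\item[(b)] if $|A_j\cap B_r|\ge|B_r|/4$, then $\lambda\rho_j\le C/r$ a.e. in $B_r$;
\item[(c)] if $|B_r\setminus A_j|\le\eta r^n$, then $|B_{r/2}\setminus A_j|=0$;
\item[(d)] if $x\in\p\cA$, then $\Per(\cA,B_r)\ge cr^{n-1}$.
\end{itemize}
\end{theorem}

\begin{proof}
Fix $i$ with $E_i\ne\emptyset$ and let $m(s):=|B_s\setminus A_i|$. We compare $\cA$ with the partition obtained by giving all of $B_s$ to the phase $i$. For a.e. $s\in(0,r)$, the energy of the interface created on $\p B_s$ is at most $2C_\Phi\cH^{n-1}(\p B_s\setminus A_i)=2C_\Phi m'(s)$. Estimating the forces by the H\"older inequality, we obtain
\begin{equation}\label{fill}
\begin{aligned}
c_\Phi\Per(\cA,B_s)&+\lambda\sum_{j\ne i}\int_{A_j\cap B_s}\rho_j\,dx\\
&\le2C_\Phi m'(s)+\lambda\int_{B_s\setminus A_i}\rho_i\,dx+\frac{c_\Phi n\omega_n^{1/n}}4\,m(s)^{\frac{n-1}n}.
\end{aligned}
\end{equation}
We use this inequality with two different choices of $i$.

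\emph{Step 1: Filling in with a previous phase.} The closures of the $E_i$ cover $\R^n$, so we can choose $i$ with $\delta_i(x)=0$. By \eqref{rho}, $\lambda\rho_i\le2C_\Psi\lambda r\le2C_\Psi/r$ in $B_r$. Thus both the right-hand side of \eqref{fill} and $\lambda\int_{B_r}\rho_i\,dx$ are at most $Cr^{n-1}$. Letting $s\nearrow r$ we get
$$
\Per(\cA,B_r)+\lambda\sum_{j=1}^{N+1}\int_{A_j\cap B_r}\delta_j\,dx\le Cr^{n-1},
$$
which contains (a). If $|A_j\cap B_r|\ge|B_r|/4$, it also gives $\inf_{B_r}\delta_j\le C/(\lambda r)$. Since $\delta_j$ is $1$-Lipschitz and $r\le1/(\lambda r)$, (b) follows from \eqref{rho}.

\emph{Step 2: Filling in with the dominant phase.} Suppose that $|B_r\setminus A_j|\le|B_r|/2$. By (b) and \eqref{fill} with $i=j$, the set $V=\R^n\setminus A_j$ satisfies the differential inequality of Lemma \ref{lem:ode} with $L=C$. This proves (c), with $\eta\le\omega_n/2$.

\emph{Step 3: The lower bound.} Let $x\in\p\cA$ and $v_j:=\min\{|A_j\cap B_r|,|B_r\setminus A_j|\}$. If some phase $j$ fills more than half of $B_r$, then $v_j>\eta r^n$ by (c). Otherwise $\sum_jv_j=|B_r|$. In both cases the relative isoperimetric inequality yields
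\[
\Per(\cA,B_r)\ge c\sum_jv_j^{\frac{n-1}n}\ge c\Big(\sum_jv_j\Big)^{\frac{n-1}n}\ge c\,\eta^{\frac{n-1}n}r^{n-1}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:tube}
Let $\cA$ be as in Theorem \ref{teo:density}, and suppose that all balls of radius $r$ centered on $\p\cA$ are admissible. Then
$$
|\cN_r(S)|\le Cr\Per(\cA,\cN_r(S))\qquad\text{for every }S\subseteq\p\cA.
$$
\end{corollary}

\begin{proof}
Take a maximal disjoint family of balls $B_r(x_l)$ with $x_l\in S$. By (d), it has at most $Cr^{1-n}\Per(\cA,\cN_r(S))$ elements, and the balls $B_{3r}(x_l)$ cover $\cN_r(S)$.
\end{proof}

\section{Existence and time regularity of GMM}\label{sec:existence}

Assume \eqref{H} and let $\cG\in\Pb$. We suppose that $G_{N+1}\ne\R^n$, since otherwise all discrete flows are constant. Let $D$ be the closed convex hull of $B_R(0)\cup G_1\cup\dots\cup G_N$, let $d_0:=\max_{x\in D}|x|$, and set
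$$
D_t:=\big\{\dist(\cdot,D)\le d_0(e^{2\gamma t/c_\Psi}-1)\big\},\qquad\mu_t:=\Per_\Phi(\cG)+\sum_{j=1}^N\|H_j-H_{N+1}\|_{L^1(D_t)}.
$$
If $\gamma=0$, as in \cite{BCK}, then $D_t=D$ and $\mu_t$ does not depend on $t$.

\begin{theorem}[\textbf{Existence and regularity of GMM}]\label{teo:existence}
Discrete flows starting from $\cG$ exist for $\lambda\ge\max\{1,2\gamma/c_\Psi\}$. Given any of them, every diverging sequence of $\lambda$'s has a subsequence along which it converges to a GMM. Every $\cM\in GMM(\func,\cG)$ satisfies $M_1(t)\cup\dots\cup M_N(t)\subseteq D_t$ and
\begin{align}
|\cM(t)\Delta\cM(s)|&\le C\mu_t\,(t-s)^{1/2},&&0<s<t,\label{holder}\\
|\cM(t)\Delta\cG|&\le C\mu_t\,t^{1/2}+2|\p\cG|,&&t>0.\label{holder0}
\end{align}
The constant $C$ depends only on $n,c_\Phi,C_\Phi,c_\Psi,C_\Psi$, and in particular not on $N$.
\end{theorem}

\begin{proof}
\emph{Step 1: Existence of minimizers.} Suppose that the bounded phases of $\cE$ lie in $D_t$, and put $D':=D_{t+1/\lambda}$. Let $y(x):=d_0+\dist(x,D)\ge|x|$. For $x\notin D'$ and $j\le N$,
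$$
\delta_j(x)\ge y(x)-d_0e^{2\gamma t/c_\Psi}>\big(1-e^{-2\gamma/(c_\Psi\lambda)}\big)y(x)\ge\frac{\gamma|x|}{c_\Psi\lambda},
$$
because $1-e^{-u}\ge u/2$ on $[0,1]$. Hence $\rho_{N+1}=0$ and $\lambda\rho_j+H_j>H_{N+1}$ a.e. outside $D'$.

Given $\cA\in\Pb$ with $\func(\cA,\cE,\lambda)<\infty$, assign $\R^n\setminus D'$ to the phase $N+1$. By \eqref{convex}, applied to $A_1,\dots,A_N$ and to $\R^n\setminus A_{N+1}$, no perimeter increases. The bulk terms decrease strictly, unless $\cA$ is unchanged. So the minimization can be restricted to partitions whose bounded phases lie in $D'$, and every minimizer is of this kind. A minimizer exists by compactness in $BV$ and lower semicontinuity. By induction, discrete flows exist, and the bounded phases of $\cL_k:=\cL(\lambda,k)$ lie in $D_{k/\lambda}$.

\emph{Step 2: Discrete estimates.} Summing the inequalities $\func(\cL_{m+1},\cL_m,\lambda)\le\func(\cL_m,\cL_m,\lambda)$, we get
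\begin{equation}\label{energy}
\Per_\Phi(\cL_k)+\lambda\sum_{m=0}^{k-1}\sigma(\cL_{m+1},\cL_m)\le\mu_t\qquad\text{for }k\le\lambda t.
\end{equation}
Fix $0\le s<t$, and put $\tau:=(t-s)^{1/2}$ and $r:=1/(\lambda\tau)$. For large $\lambda$ all balls of radius $r$ centered in $D_t$ are admissible, by the absolute continuity of the integrals of $|H_j|^n$. For $1\le m<[\lambda t]$ the partition $\cL_m$ is a minimizer. Therefore \eqref{cheb}, Corollary \ref{cor:tube} and \eqref{energy} give
$$
|\cL_{m+1}\Delta\cL_m|\le\frac{C\mu_t}{\lambda\tau}+C\tau\lambda\,\sigma(\cL_{m+1},\cL_m).
$$
Summing over $m$ and using \eqref{energy} again,
\begin{equation}\label{discrete}
\limsup_{\lambda\to\infty}\big|\cL_{[\lambda t]}\Delta\cL_{\max\{1,[\lambda s]\}}\big|\le C\mu_t\Big(\frac{t-s}\tau+\tau\Big)=2C\mu_t(t-s)^{1/2}.
\end{equation}
For the first step, \eqref{cheb} and \eqref{energy} give $|\cL_1\Delta\cG|\le2|\cN_r(\p\cG)|+C\mu_1/(\lambda r)$ for every $r>0$. Letting $\lambda\to\infty$ and then $r\to0$, we find
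\begin{equation}\label{first}
\limsup_{\lambda\to\infty}|\cL_1\Delta\cG|\le2|\p\cG|.
\end{equation}

\emph{Step 3: Passage to the limit.} By Step 1, \eqref{energy} and a diagonal argument, any diverging sequence has a subsequence along which $\cL(\lambda,[\lambda t])$ converges for all rational $t\ge0$. By \eqref{discrete}, it is then a Cauchy sequence in $L^1$ for every $t>0$. The limit belongs to $\Pb$, again by Step 1 and \eqref{energy}. The assertions on an arbitrary GMM follow from Step 1, \eqref{discrete} and \eqref{first}.
\end{proof}

\subsection{Optimality}\label{sec:optimal}
The exponent in \eqref{holder} cannot be increased. Indeed, in the Euclidean two-phase case a ball of radius $r$ loses its volume $\omega_nr^n$ in the time $r^2/(2n-2)$, while $\mu_t$ is of order $r^{n-1}$; now let $r\to0$. The growth exponent in \eqref{H} cannot be increased either: if $N=1$, $H_2=0$ and $H_1=-|x|^q$ with $q>1$, testing with large balls shows that $\func(\cdot,\cG,\lambda)$ is unbounded from below.

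It remains to discuss the integrability of the forces. We use the classical fact that a set with variational curvature in $L^p$, $p<n$, may have a boundary of positive measure (see \cite{GM}).

\begin{proposition}
Let $N=1$, $\phi_1=\phi_2=\frac12|\cdot|$ and $H_2=0$. There exist a compactly supported $H_1\in\bigcap_{1\le p<n}L^p(\R^n)$ and a GMM which is discontinuous at $t=1$.
\end{proposition}

\begin{proof}
Let $(y_m)$ be dense in $U:=B_1(0)$, and let $z_0\in C_c^\infty(\R^n;\R^n)$ satisfy $|z_0|\le1$ and $z_0=\nu_U$ on $\p U$. We define balls $U_k=B_{r_k}(x_k)$ and fields $z_k$ by induction.

Put $O_k:=U\setminus\bigcup_{l<k}\overline{U_l}$. For $k\in\{2m-1,2m\}$ choose $x_k\in O_k$ with $|x_k-y_m|\le\dist(y_m,O_k)+1/m$, and $r_k$ with $B_{2r_k}(x_k)\subset\subset O_k$. By a convex combination with a cut-off function, we modify $z_{k-1}$ inside $B_{2r_k}(x_k)$ to get a smooth field $z_k$ with
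$$
|z_k|\le1,\qquad z_k=(-1)^k\nu_{U_k}\ \text{ on }\p U_k,\qquad|\nabla(z_k-z_{k-1})|\le C/r_k+\|\nabla z_{k-1}\|_\infty.
$$
We take $r_k\le4^{-k}$ so small that $\|\nabla(z_k-z_{k-1})\|_{L^{n-1/k}}\le2^{-k}$. Then $z_k$ converges to some $z$ in $W^{1,p}$ for all $p<n$, and $z=z_k$ in $U_k$.

Set $H_1:=-\Div z$. Since $|z_k|\le1$, we have $P(A)+\int_AH_1\,dx\ge0$ for every bounded set $A$ of finite perimeter. Equality holds for
$$
F:=\bigcup_{k\text{ even}}U_k\qquad\text{and}\qquad F':=U\setminus\bigcup_{k\text{ odd}}U_k,
$$
because $\int_U\Div z\,dx=P(U)$ and $\int_{U_k}\Div z\,dx=(-1)^kP(U_k)$.

Up to a null set, $F\Delta F'$ equals $S:=\bigcap_kO_k$, and $|S|>0$. By the choice of the centers, each point of $S$ is a limit both of even and of odd balls. Hence $S\subseteq\p F\cap\p F'$, and passing from $F$ to $F'$ costs no dissipation. Thus taking the bounded phase equal to $F$ for $k<\lambda$ and to $F'$ for $k\ge\lambda$ defines a discrete flow. Along integer $\lambda$ it converges to $F$ for $t<1$ and to $F'$ for $t\ge1$.
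\end{proof}

\section{Sharp energy dissipation}\label{sec:dissipation}

In the rest of the paper we assume that
\begin{equation}\label{iso}
\phi_j=\psi_j=a_j|\cdot|,\qquad a_j>0,\qquad H_j=0,
\end{equation}
and constants may depend on $n$, $N$ and the $a_j$. Let $a_{ij}:=a_i+a_j$. For a family $(f_i)$ of functions or vector fields, and for functions $q_{ij}(x,\nu)$, we write
$$
f_{ij}:=\frac{f_i-f_j}{a_{ij}},\qquad\langle q_{ij}\rangle_\cA:=\sum_{i<j}a_{ij}\int_{\Sigma_{ij}(\cA)}q_{ij}(x,\nu_{ij})\,d\cH^{n-1}.
$$
By \eqref{structure} and the divergence theorem, for compactly supported Lipschitz fields $Y_i$,
\begin{equation}\label{gauss}
\Per_\Phi(\cA)=\langle1\rangle_\cA,\qquad\sum_i\int_{A_i}\Div Y_i\,dx=\langle Y_{ij}\cdot\nu\rangle_\cA.
\end{equation}

We call $\cA$ a \emph{$\lambda$-minimizer} if it minimizes $\func(\cdot,\cE,\lambda)$ for some $\cE\in\Pb$. The dilation by $\lambda^{1/2}$ turns $\lambda$-minimizers into $1$-minimizers, for which all balls of radius at most $1$ are admissible.

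\subsection{Flatness of minimizers}
We start with a version of the infiltration lemma of White and Leonardi \cite{White,Leonardi}.

\begin{lemma}\label{lem:two}
There is $\eta_1>0$ with the following property. Let $\cA$ be a $1$-minimizer, $B_r=B_r(x)$ with $r\le1$, and $i\ne j$. Suppose that $A_i$ and $A_j$ each fill at least a quarter of $B_r$, and that $|B_r\setminus(A_i\cup A_j)|\le\eta_1r^n$. Then $|B_{r/2}\setminus(A_i\cup A_j)|=0$, and
$$
P(A_i,B_{r/2})\le P(F,B_{r/2})+\frac Cr|F\Delta A_i|\qquad\text{whenever }F\Delta A_i\subset\subset B_{r/2}.
$$
\end{lemma}

\begin{proof}
By Theorem \ref{teo:density}(b), $\rho_i,\rho_j\le C/r$ in $B_r$. Let $V$ be the union of the other phases and $m(s):=|V\cap B_s|$. For a given $s<r$ we may suppose, by symmetry, that $P(A_j,B_s)\le P(A_i,B_s)$. Give $V\cap B_s$ to the phase $i$. Its perimeter in $B_s$ becomes $P(A_j,B_s)$, so it does not increase. Minimality therefore yields, for a.e. $s$,
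$$
c_\Phi P(V,B_s)\le\sum_{l\ne i,j}a_lP(A_l,B_s)\le2C_\Phi m'(s)+\frac Cr\,m(s).
$$
Lemma \ref{lem:ode} gives the first assertion. The second follows by replacing $(A_i,A_j)$ with $(F,\R^n\setminus F)$ inside $B_{r/2}$.
\end{proof}

We say that $x\in\p\cA$ is \emph{$(\eps,r)$-flat} if only two phases meet $B_r(x)$, and they coincide there with the two sides of the graph of an $\eps$-Lipschitz function over a hyperplane. In this case all points of $\p\cA\cap B_{r/2}(x)$ are $(\eps,r/2)$-flat.

\begin{proposition}[\textbf{Uniform partial regularity}]\label{prop:flat}
For every $\eps>0$ there is $\theta\in(0,1)$ such that, for every $\lambda$ and every $\lambda$-minimizer $\cA$, the set $S$ of points of $\p\cA$ which are not $(\eps,\theta\lambda^{-1/2})$-flat satisfies $\Per(\cA,S)\le\eps\Per(\cA)$.
\end{proposition}

\begin{proof}
We may take $\lambda=1$. By Theorem \ref{teo:density}(d), $\p\cA$ is covered by at most $C\Per(\cA)$ closed balls of radius $1/2$. So it suffices to find, for each $\eps'>0$, a $\theta$ such that $\Per(\cA,S\cap K)\le\eps'$ for all $1$-minimizers $\cA$ and all such balls $K$.

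If this fails then, after translations, there are a fixed ball $K$ and $1$-minimizers $\cA^k$ with $\Per(\cA^k,S^k\cap K)>\eps'$, where $S^k$ corresponds to $\theta=1/k$. By Theorem \ref{teo:density}(a), a subsequence converges in $L^1_{\rm loc}$ to a partition $\cA$, not necessarily bounded. Call a point \emph{good} if it has a neighbourhood which is disjoint from $S^k$ for all large $k$.

If $x\in A_j$, then $|B_r(x)\setminus A_j|<\eta r^n$ for some $r\le1$. The same holds for $A^k_j$ with $k$ large, so $x$ is good by Theorem \ref{teo:density}(c). If $x\in\Sigma_{ij}(\cA)$, both $A_i$ and $A_j$ have density $1/2$ at $x$. Hence, for a small fixed $r$, Lemma \ref{lem:two} applies to $\cA^k$ for all large $k$. Theorem \ref{teo:DGT}, applied to $A_i^k$ in $B_{r/2}(x)$, shows that $x$ is good.

By \eqref{structure}, the points which are not good form an $\cH^{n-1}$-null set. Given $\eps''>0$, cover them by open balls of radii $r_l\le1$ with $\sum_lr_l^{n-1}\le\eps''$. The part of $K$ outside these balls is compact and consists of good points, so it misses $S^k$ for large $k$. By Theorem \ref{teo:density}(a), $\Per(\cA^k,S^k\cap K)\le C\eps''$. This is a contradiction for small $\eps''$.
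\end{proof}

\subsection{The one-step inequality}
From now on $h:=1/\lambda$. The next proposition gives the dissipation with the exact constant, from below and from above.

\begin{proposition}\label{prop:expansion}
Let $\cE$ be a $\lambda$-minimizer. Let the functions $f_1,\dots,f_{N+1}$ and the vector field $X$ have $C^1(\R^n)$-norm at most $L$, and set $\cE':=({\rm id}+hX)(\cE)$. Then, for small $h$ and every $\cA\in\Pb$,
\begin{align}
\sum_i\int(\chi_{A_i}-\chi_{E_i})f_i\,dx-\lambda\sigma(\cA,\cE)&\le\frac h2\langle f_{ij}^2\rangle_\cE+o(h)\Per(\cE),\label{lower}\\
\lambda\sigma(\cE',\cE)&\le\frac h2\langle(X\cdot\nu)^2\rangle_\cE+o(h)\Per(\cE).\label{upper}
\end{align}
Here $o(h)/h\to0$ as $h\to0$, at a rate depending only on $L$, $n$, $N$ and the $a_j$.
\end{proposition}

\begin{proof}
Let $\rho_l$ and $\delta_l$ be the functions associated with $\cE$. We treat the two inequalities together, by setting
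\begin{align*}
G&:=\max_l\,(f_l-f_j-\lambda\rho_l)\ \text{ on }E_j,&q_{ij}&:=\tfrac12f_{ij}^2&&\text{for \eqref{lower}},\\
G&:=\lambda\rho_l\ \text{ on }E'_l,&q_{ij}&:=\tfrac12(X\cdot\nu)^2&&\text{for \eqref{upper}}.
\end{align*}
In both cases the left-hand side is at most $\int G\,dx$. By \eqref{rho}, and since $\delta_l\le Lh$ on $E_l'$, there is $M=M(L)$ such that $0\le G\le M$ and only the phases $l$ with $\delta_l(x)<Mh$ contribute to $G(x)$. In particular $G=0$ outside $\cN_{Mh}(\p\cE)$.

Fix $\eps\in(0,1/2)$ and let $\theta$ be given by Proposition \ref{prop:flat}. Put
$$
r:=\theta\sqrt h,\qquad\ell:=Mh/\eps,
$$
and let $h\le\eps$ be so small that $12\ell\le r$. Let $S$ be the set of points of $\p\cE$ which are not $(\eps,r/2)$-flat. The constants below may depend on $L$, but not on $\eps$ or $h$.

\emph{Step 1: Flat balls.} We claim that
\begin{equation}\label{local}
\int_{B_\ell(z)}G\,dx\le h\big\langle(q_{ij}+C\eps)\chi_{B_{(1+2\eps)\ell}(z)}\big\rangle_\cE\qquad\text{for }z\notin\cN_{2\ell}(S).
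\end{equation}
If $B_{2\ell}(z)$ misses $\p\cE$, the left-hand side vanishes. Otherwise $B_{2\ell}(z)$ contains an $(\eps,r/2)$-flat point. Then in $B_{4\ell}(z)$ the partition consists of a phase $E_i$ below and a phase $E_j$ above the graph $\Gamma$ of an $\eps$-Lipschitz function $u:e^\perp\to\R$, where $|e|=1$. No other phase contributes to $G$ in $B_\ell(z)$.

Write $x\in B_\ell(z)$ as $x=p+se$ with $p\in\Gamma$. The distances of $x$ from $\p E_i$, from $\p E_j$ and from $\Gamma$ have a common value $d$, and
$$
|s|/(1+\eps)\le d\le|s|.
$$
If $G(x)\ne0$, then $|s|\le2Mh=2\eps\ell$, and so $p\in B_{(1+2\eps)\ell}(z)$.

In the case of \eqref{lower}, for $\pm s>0$ we have
$$
G(x)=a_{ij}\Big(\pm f_{ij}(x)-\frac dh\Big)^+\le a_{ij}\Big(\pm f_{ij}(p)+C\eps-\frac{|s|}{(1+\eps)h}\Big)^+.
$$
Hence the integral of $G$ in $s$ is at most $a_{ij}h\big(\frac12f_{ij}(p)^2+C\eps\big)$.

In the case of \eqref{upper}, $G(x)\ne0$ means that $x=y+hX(y)$ with $y$ on the other side of $\Gamma$. The signed height of $x$ above $\Gamma$, minus that of $y$, differs from $hX(p)\cdot e$ by at most $C\eps h$. Therefore $|s|\le h(\pm X(p)\cdot e+C\eps)$ for $\pm s>0$. Moreover $G\le a_{ij}|s|/h$, and $|\nu_{ij}-e|\le\eps$ a.e. on $\Gamma\cap B_{4\ell}(z)$. Hence the integral of $G$ in $s$ is at most $a_{ij}h\big(\frac12(X\cdot\nu_{ij})^2(p)+C\eps\big)$.

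In both cases \eqref{local} follows by Fubini's theorem, since the projection of $\Gamma$ onto $e^\perp$ does not increase area.

\emph{Step 2: Averaging.} We integrate \eqref{local} over $z\notin\cN_{2\ell}(S)$ and divide by $\omega_n\ell^n$. This gives
$$
\int_{\R^n\setminus\cN_{3\ell}(S)}G\,dx\le(1+2\eps)^nh\langle q_{ij}+C\eps\rangle_\cE\le h\langle q_{ij}\rangle_\cE+C\eps h\Per(\cE).
$$

\emph{Step 3: The remaining region.} The points of $\cN_{3\ell}(S)$ where $G\ne0$ lie within distance $Mh$ of $\p\cE\cap\cN_{4\ell}(S)$. Since $5\ell<r/2$, no point of $\p\cE\cap\cN_{5\ell}(S)$ is $(\eps,r)$-flat. By Corollary \ref{cor:tube} and Proposition \ref{prop:flat},
$$
\int_{\cN_{3\ell}(S)}G\,dx\le CM^2h\Per(\cE,\cN_{5\ell}(S))\le C\eps h\Per(\cE).
$$
As $\eps$ is arbitrary, the proof is complete.
\end{proof}

Let $\nabla X$ denote the Jacobian matrix, and set $\Div_\nu X:=\Div X-\nu\cdot(\nabla X)\nu$.

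\begin{corollary}\label{cor:step}
Under the assumptions of Proposition \ref{prop:expansion}, let $\cA$ minimize $\func(\cdot,\cE,\lambda)$. Then
\begin{equation}\label{step}
\begin{aligned}
\Per_\Phi(\cA)-\Per_\Phi(\cE)&+\sum_i\int(\chi_{A_i}-\chi_{E_i})f_i\,dx\\
&\le h\Big\langle\Div_\nu X+\frac12(X\cdot\nu)^2+\frac12f_{ij}^2\Big\rangle_\cE+o(h)\Per(\cE).
\end{aligned}
\end{equation}
\end{corollary}

\begin{proof}
By the area formula, $\Per_\Phi(\cE')=\Per_\Phi(\cE)+h\langle\Div_\nu X\rangle_\cE+O(h^2)\Per(\cE)$. Now add \eqref{lower} and \eqref{upper} to the inequality $\func(\cA,\cE,\lambda)\le\func(\cE',\cE,\lambda)$.
\end{proof}

In the next theorem the measures $\omega^t_{ij}$ are the limits of the discrete interfaces, and $V_{ij}$ and $\kappa_{ij}$ are their normal velocity and mean curvature. For a smooth evolution with multiplicity one, \eqref{EDI} is equivalent to $V_{ij}=-\kappa_{ij}$, and \eqref{curvature} contains the balance condition at the junctions.

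\begin{theorem}[\textbf{Energy-dissipation inequality}]\label{teo:EDI}
Assume \eqref{iso}, and let $\cG\in\Pb$ and $\cM\in GMM(\func,\cG)$. For $i<j$ there are weakly measurable families $(\omega_{ij}^t)_{t>0}$ of finite positive measures on $\R^n\times\mathbb S^{n-1}$, and functions $V_{ij},\kappa_{ij}\in L^2(\omega^t_{ij}\,dt)$, with the following properties. Write $\langle q_{ij}\rangle_t:=\sum_{i<j}\int q_{ij}\,d\omega_{ij}^t$. For all smooth $Y_i$, $f_i$, $X$ with compact support in $\R^n\times(0,\infty)$,
\begin{align}
\sum_i\int_0^\infty\!\!\int_{M_i(t)}\Div Y_i\,dx\,dt&=\int_0^\infty\langle Y_{ij}\cdot\nu\rangle_t\,dt,\label{compatible}\\
-\sum_i\int_0^\infty\!\!\int_{M_i(t)}\p_tf_i\,dx\,dt&=\int_0^\infty\langle V_{ij}f_{ij}\rangle_t\,dt,\label{velocity}\\
\int_0^\infty\langle\Div_\nu X\rangle_t\,dt&=\int_0^\infty\langle\kappa_{ij}X\cdot\nu\rangle_t\,dt.\label{curvature}
\end{align}
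Moreover, for a.e. $T>0$,
\begin{equation}\label{EDI}
\langle1\rangle_T+\frac12\int_0^T\langle V_{ij}^2+\kappa_{ij}^2\rangle_t\,dt\le\Per_\Phi(\cG).
\end{equation}
\end{theorem}

\begin{proof}
Consider a discrete flow and a sequence defining $\cM$. The interfaces stay in a fixed compact set. The functions $t\mapsto\Per_\Phi(\cL(\lambda,[\lambda t]))$ are nonincreasing and bounded by $\Per_\Phi(\cG)$. Hence, along a subsequence, the measures $q\mapsto\int\langle q_{ij}\rangle_{\cL(\lambda,[\lambda t])}\,dt$ converge weakly to measures of the form $\omega^t_{ij}\,dt$. By Helly's theorem we may also assume that $\Per_\Phi(\cL(\lambda,[\lambda T]))\to\langle1\rangle_T$ for a.e. $T$. Identity \eqref{compatible} follows from \eqref{gauss}.

Denote the left-hand sides of \eqref{velocity} and \eqref{curvature} by $I_1(f)$ and $I_2(X)$. Fix $T$ as above and test functions supported in $\R^n\times(0,T)$. We sum \eqref{step}, with $\cE=\cL(\lambda,k)$, $f_i(\cdot,kh)$ and $X(\cdot,kh)$, over $1\le k<[\lambda T]$. Summing by parts and passing to the limit, we obtain
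$$
\langle1\rangle_T+\Big[I_1(f)-\frac12\int_0^T\langle f_{ij}^2\rangle_t\,dt\Big]+\Big[-I_2(X)-\frac12\int_0^T\langle(X\cdot\nu)^2\rangle_t\,dt\Big]\le\Per_\Phi(\cG).
$$
By homogeneity, $I_1$ and $I_2$ are bounded linear functionals of $(f_{ij})$ and of $X\cdot\nu$, respectively, in the norm of $\bigoplus_{i<j}L^2(\omega^t_{ij}\,dt)$, with bounds independent of $T$. The Riesz theorem gives $V$ and $\kappa$, in the closures of these two subspaces, satisfying \eqref{velocity} and \eqref{curvature}. Both subspaces are stable under multiplication by smooth functions of $t$. So we may let $f_{ij}\to V_{ij}\chi_{(0,T)}$ and $X\cdot\nu\to-\kappa_{ij}\chi_{(0,T)}$ in the last inequality, which yields \eqref{EDI}.
\end{proof}

\section{Consistency with classical solutions}\label{sec:consistency}

The following notion is that of \cite[Definition 2]{FHLS} and \cite[Definition 2]{HL1}, with surface tensions $a_{ij}$. We require only Lipschitz regularity of the fields.

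\begin{definition}[\textbf{Calibrated flow}]
Let $\cC:[0,T]\to\Pb$ be $L^1$-continuous, with $|\p\cC(t)|=0$ for all $t$. Set $d_{ij}(x,t):=\min\{1,\dist(x,\Sigma_{ij}(\cC(t)))\}$. We say that $\cC$ is calibrated if there are compactly supported vector fields $\xi_1,\dots,\xi_{N+1},X$ on $\R^n\times[0,T]$ and constants $c,C>0$ with the following properties. The $\xi_i$ are Lipschitz, and $X$ is continuous and uniformly Lipschitz in $x$. For all $i\ne j$,
\begin{gather}
\xi_{ij}=\nu_{ij}\ \text{ on }\Sigma_{ij}(\cC(t)),\qquad|\xi_{ij}|\le1-c\,d_{ij}^2,\label{cal1}\\
|J_1|^2+|J_2|^2+|J_3|\le C\,d_{ij}^2\quad\text{a.e.},\label{cal2}
\end{gather}
where, with $\xi=\xi_{ij}$ and $\dot\xi:=\p_t\xi+(\nabla\xi)X$,
$$
J_1:=\dot\xi+(\nabla X)^{\mathsf T}\xi,\qquad J_2:=X\cdot\xi+\Div\xi,\qquad J_3:=\xi\cdot\dot\xi.
$$
\end{definition}

\begin{theorem}[\textbf{Consistency}]\label{teo:consistency}
Assume \eqref{iso}, and let $\cC$ be calibrated on $[0,T]$. Then every discrete flow starting from $\cG:=\cC(0)$ satisfies
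$$
\lim_{\lambda\to\infty}|\cL(\lambda,[\lambda t])\Delta\cC(t)|=0\qquad\text{for all }t\in[0,T].
$$
Moreover, $\Per_\Phi(\cL(\lambda,[\lambda t]))\to\Per_\Phi(\cC(t))$ for all $t\in[0,T)$.
\end{theorem}

\begin{proof}
In this proof the constants may also depend on $\cC$ and on its calibration.

\emph{Step 1: Regularization.} Fix $T'<T$ and $0<\eps<T-T'$. Convolve $\xi_i$ and $X$ with a smooth probability kernel supported in $B_\eps(0)\times(-\eps,0)$. The resulting fields $\xi_i^\eps$, $X^\eps$ are smooth on $\R^n\times[0,T']$ and converge uniformly as $\eps\to0$. Moreover $|\xi^\eps_{ij}|\le1$ and $|X^\eps|+|\nabla X^\eps|\le C$.

Each $J_m$ is a sum of products in which at most one factor is a derivative, hence bounded, while the other factors are bounded and uniformly continuous. So the expression $J_m^\eps$ formed with the regularized fields differs from the convolution of $J_m$ by a quantity tending uniformly to zero. Since $c\,d_{ij}^2\le1-|\xi_{ij}|$, we deduce from \eqref{cal2} that
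\begin{equation}\label{cal3}
|J^\eps_1|^2+|J^\eps_2|^2+|J^\eps_3|\le C(1-|\xi^\eps_{ij}|)+\beta_\eps,\qquad\beta_\eps\to0\ \text{ as }\eps\to0.
\end{equation}

\emph{Step 2: The relative entropy.} Write $\cL_k:=\cL(\lambda,k)$, with phases $L_{k,i}$. By \eqref{gauss},
$$
\cR_k:=\langle1-\xi^\eps_{ij}(\cdot,kh)\cdot\nu\rangle_{\cL_k}=\Per_\Phi(\cL_k)-\sum_i\int_{L_{k,i}}\Div\xi_i^\eps(\cdot,kh)\,dx.
$$
Let $k\ge1$ and $(k+1)h\le T'$. We apply \eqref{step} with $\cE=\cL_k$, the field $X^\eps(\cdot,kh)$ and $f_i=-\Div\xi_i^\eps(\cdot,(k+1)h)$. In the rest of this step we drop the index $\eps$ from the fields, write $\xi$ for $\xi_{ij}$, and evaluate everything at time $kh$. For fixed $\eps$ we obtain, uniformly in $k$,
$$
\cR_{k+1}-\cR_k\le h\Big\langle\Div_\nu X+\frac12(X\cdot\nu)^2+\frac12(\Div\xi)^2-\p_t\xi\cdot\nu\Big\rangle_{\cL_k}+o(h).
$$
The field
$$
W_i:=(\nabla X)\xi_i+(\Div\xi_i)X-(\nabla\xi_i)X-(\Div X)\xi_i
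$$
is the divergence of the antisymmetric matrix $X\otimes\xi_i-\xi_i\otimes X$. Hence $\Div W_i=0$, and $\langle W_{ij}\cdot\nu\rangle_{\cL_k}=0$ by \eqref{gauss}. After adding $W_{ij}\cdot\nu$, the integrand above becomes
$$
(1-\xi\cdot\nu)\Div X-(\nu-\xi)\cdot(\nabla X)(\nu-\xi)+\frac12\big(J_2+X\cdot(\nu-\xi)\big)^2-(\nu-\xi)\cdot J_1-J_3.
$$
We have $|\nu-\xi|^2\le2(1-\xi\cdot\nu)$ and $1-|\xi|\le1-\xi\cdot\nu$. By \eqref{cal3}, the integrand is therefore at most $C(1-\xi\cdot\nu)+C\beta_\eps$. Consequently
\begin{equation}\label{gronwall}
\cR_{k+1}\le(1+Ch)\cR_k+Ch\beta_\eps+o(h),
\end{equation}
with $C$ independent of $\eps$.

\emph{Step 3: Inclusion of the interfaces.} By \eqref{first}, $\cL_1\to\cG$ in $L^1$, and $\Per_\Phi(\cL_1)\le\Per_\Phi(\cG)$. Hence, by \eqref{cal1},
$$
\limsup_{\lambda\to\infty}\cR_1\le\langle1-\xi_{ij}^\eps(\cdot,0)\cdot\nu\rangle_\cG\le C\eps.
$$
We iterate \eqref{gronwall} and let first $\lambda\to\infty$ and then $\eps\to0$. Since $T'$ is arbitrary, the original fields satisfy
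\begin{equation}\label{vanish}
\lim_{\lambda\to\infty}\langle1-\xi_{ij}(\cdot,t)\cdot\nu\rangle_{\cL(\lambda,[\lambda t])}=0\qquad\text{for all }t\in[0,T).
\end{equation}
Let $\cM$ be any GMM obtained from the discrete flow. By Theorem \ref{teo:existence}, it is continuous on $[0,T]$. On a closed ball disjoint from $\p\cC(t)$, all $|\xi_{ij}(\cdot,t)|$ are bounded away from $1$. By \eqref{vanish} and lower semicontinuity, $\cM(t)$ has no perimeter inside such a ball. Thus
\begin{equation}\label{inclusion}
\p\cM(t)\subseteq\p\cC(t)\qquad\text{for all }t\in[0,T).
\end{equation}

\emph{Step 4: Identification of the phases.} By \eqref{cal1}, the set
$$
O:=\{(x,t)\in\R^n\times[0,T):\ x\notin\p\cC(t)\}
$$
consists of the points where all the Lipschitz functions $w_{ij}:=1-|\xi_{ij}|^2$ are positive. In particular it is relatively open. If $B\times I\subset O$, with $B$ a ball and $I$ an interval, then by \eqref{inclusion} a single phase of $\cM(t)$ fills $B$ for each $t\in I$. By continuity in time, this phase does not depend on $t$. So the index of the phase of $\cM(t)$ containing $x$ is locally constant in $O$. The same is true for $\cC$.

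By \eqref{cal1} and \eqref{cal2}, $|\p_tw_{ij}+X\cdot\nabla w_{ij}|=2|J_3|\le Cw_{ij}$ a.e. Since the flow of $X$ is bi-Lipschitz, it follows that $w_{ij}(x(t),t)\le e^{C(t-s)}w_{ij}(x(s),s)$ for $s<t$ along almost every trajectory of $X$, and by continuity along all of them. Hence the backward trajectory from a point of $O$ stays in $O$ down to time $0$, where $\cM$ and $\cC$ agree. The two indices therefore coincide throughout $O$. As $|\p\cC(t)|=0$, we get $\cM(t)=\cC(t)$ for $t<T$, and for $t=T$ by continuity.

By Theorem \ref{teo:existence}, every diverging sequence of $\lambda$'s has a subsequence producing a GMM. So the whole discrete flow converges to $\cC$ on $[0,T]$. Finally, \eqref{vanish}, \eqref{gauss} and \eqref{cal1} give, for $t<T$,
\[
\lim_{\lambda\to\infty}\Per_\Phi(\cL(\lambda,[\lambda t]))=\sum_i\int_{C_i(t)}\Div\xi_i(\cdot,t)\,dx=\Per_\Phi(\cC(t)).\qedhere
\]
\end{proof}

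Suppose that the $a_{ij}$ are the edge lengths of a nondegenerate $N$-simplex. This holds if all the $a_j$ are equal, and for arbitrary $a_j$ if $N\le2$. Under this condition the following flows are known to be calibrated:
\begin{itemize}
\item[(i)] for $n=2$, every strong solution on $[0,T]$ in the sense of \cite[Definition 16]{FHLS}, by \cite[Theorem 6]{FHLS}. These are regular networks moving smoothly by curvature without topological changes, with Herring's condition at the triple junctions (angles of $120^\circ$ in the Euclidean case);
\item[(ii)] for $n=3$ and $N=2$, every regular double bubble smoothly evolving by mean curvature on $[0,T]$ in the sense of \cite[Definition 10]{HL1}, by \cite[Theorem 3]{HL1}.
\end{itemize}
Theorem \ref{teo:consistency} thus gives the following answer to the question of \cite{BCK}.

\begin{corollary}\label{cor:networks}
Assume \eqref{iso} and the simplex condition, and let $\cC$ be as in {\rm(i)} or {\rm(ii)}. Then every $\cM\in GMM(\func,\cC(0))$ satisfies $\cM(t)=\cC(t)$ for all $t\in[0,T]$.
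\end{corollary}

\end{document}
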